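\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=2.3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\bA}{\mathbb A}
\newcommand{\oA}{\overline{\mathbb A}}
\newcommand{\sH}{\mathscr H}
\newcommand{\cC}{\mathcal C}
\newcommand{\hB}{\widehat B}
\newcommand{\bq}{\mathbf q}
\newcommand{\ba}{\mathbf a}
\newcommand{\bi}{\mathbf i}
\newcommand{\bj}{\mathbf j}
\newcommand{\la}{\lambda}
\newcommand{\bla}{{\boldsymbol\lambda}}
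\newcommand{\bnu}{{\boldsymbol\nu}}
\newcommand{\bpi}{{\boldsymbol\pi}}
\newcommand{\sts}{\mathsf s}
\newcommand{\stt}{\mathsf t}
\newcommand{\stu}{\mathsf u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\lb}[1]{\langle #1\rangle}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Std}{Std}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The orientifold Ariki--Koike algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct analogues of the Ariki--Koike algebras for the two-boundary Hecke algebra, that is, for the affine Hecke algebra of type $C$ with three parameters. They are cellular quotients whose dimensions do not depend on the parameters or on the field, and every finite-dimensional module factors through one of them. The same construction gives graded cellular quotients of the orientifold quiver Hecke algebras, with a tableau formula for their graded dimensions. We prove that the complex decomposition matrices of both families are computed by an LLT-style algorithm, for all values of the parameters.
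\end{abstract}

\maketitle

\section{Introduction}

Much of the representation theory of affine Hecke algebras of type $A$ passes through the Ariki--Koike algebras \cite{AK}. These are finite-dimensional quotients whose dimension is independent of the parameters, and every finite-dimensional module factors through one of them. They are cellular \cite{GL,DJM}, and graded cellular when viewed as quotients of quiver Hecke algebras \cite{BK,HM}. Their complex decomposition numbers are given by canonical bases \cite{LLT,Ari}.

In type $C$ the affine Hecke algebra $H_n$ has three parameters $q,q_0,q_n$, and it governs lattice models with two boundaries \cite{DR}. Its graded counterparts are the orientifold quiver Hecke algebras of Varagnolo--Vasserot \cite{VV}. Poulain d'Andecy--Walker \cite{PW} imitated the type $A$ definition by imposing a polynomial relation on the first Jucys--Murphy element. The resulting quotients are graded, but we know of no basis or dimension formula for them. Recently, Bowman, Daugherty, De Visscher, Muth and Poulain d'Andecy \cite{BDDMP} realised the symplectic blob algebras as explicit graded cellular quotients, and drew attention to the absence of any Ariki--Koike construction in this setting. Their algebras see only the modules which factor through the two-boundary Temperley--Lieb algebra.

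This paper gives such a construction for the whole of $H_n$. An {\sf $\ell$-shape} is a bipartition together with a list of $\ell$ rows, possibly empty, with $n$ boxes in all. A {\sf standard orientifold tableau} fills these boxes with one number from each pair $\pm1,\dots,\pm n$. The entries increase along rows, and in the bipartition they are positive and also increase down columns.

\begin{thmA}
Let $R=\ZZ[q^{\pm1},q_0^{\pm1},q_n^{\pm1}]$ and $\ell\geq0$. The quotient $H_n^\ell$ of $H_n[\kappa_1,\dots,\kappa_\ell]$ given in Definition~\ref{def:AK} has the following properties.
\begin{enumerate}
\item[$(i)$] It is free over $R[\kappa_1,\dots,\kappa_\ell]$, of rank
\[
\sum_{n_0+n_1+\dots+n_\ell=n}\binom{n}{n_0,n_1,\dots,n_\ell}^{2}\,2^{2n-n_0}\,n_0!\,.
\]
\item[$(ii)$] It is semisimple over the algebraic closure of the field of fractions. The simple modules are in bijection with the $\ell$-shapes, and have bases of Jucys--Murphy eigenvectors indexed by standard orientifold tableaux.
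\item[$(iii)$] Every specialisation to an algebraically closed field is cellular.
\item[$(iv)$] Every finite-dimensional module for a specialisation of $H_n$ to a field factors through $H_n^\ell$, for some $\ell$ and some values of $\kappa_1,\dots,\kappa_\ell$ in that field.
\end{enumerate}
\end{thmA}

Now let $\Bbbk$ be a field of characteristic different from $2$ and let $q,\alpha_1,\alpha_2\in\Bbbk^\times$ be arbitrary. Let $\sH_\beta$ be the orientifold quiver Hecke algebra of a Weyl group orbit $\beta$ of residue sequences.

\begin{thmB}
The quotient $\sH^\ell_\beta$ of $\sH_\beta$ given in Definition~\ref{def:AK} is a finite-dimensional graded cellular algebra, and
\[
\dim_v\big(e_\bi\sH^\ell_\beta e_\bj\big)=\sum_{\bla}b^\ell_\bla(v)\sum_{\res(\sts)=\bi,\ \res(\stt)=\bj}v^{\deg\sts+\deg\stt}.
\]
Here $\bla$ runs over the residue shapes, $\sts$ and $\stt$ are standard orientifold tableaux of that shape, and $b_\bla^\ell(v)$ is the product \eqref{eq:b}. Every finite-dimensional graded quotient of $\sH_\beta$ is a quotient of $\sH^\ell_\beta$ for all large $\ell$.
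\end{thmB}

\begin{thmC}
Over $\CC$, the graded decomposition numbers of $\sH^\ell_\beta$ are the polynomials $n_{\bla\bnu}(v)$ computed from graded tableaux by the recursion \eqref{eq:LLT}. The decomposition numbers of every complex specialisation of $H_n^\ell$ are their values at $v=1$.
\end{thmC}

\smallskip\noindent{\bf The cyclotomic relation. }
We enlarge $H_n$ to an algebra $\bA$ of strings which move on a line with a mirror at the origin. The algebra $H_n$ is the corner in which the strings are far from the mirror and from each other. The relation is imposed on the strings close to the mirror. In the graded case it is short: if $j$ strings, with dots $y_1,\dots,y_j$, lie within distance $\frac12$ of the mirror, then the complete symmetric polynomials in $y_1^2,\dots,y_j^2$ of degree greater than $\ell-j$ are zero. To analyse the quotient we filter $\bA$ by how close the strings can be pulled to the mirror. The relation then cuts each layer down to a finite free module.

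\smallskip\noindent{\bf Earlier work. }
The algebra $\bA$ is an instance of Webster's weighted algebras \cite{Web16,Web17}, attached to the representation in Kato's exotic nilpotent cone \cite{Kat}. Orientifold algebras with red strings also appear in \cite{SSX}. Our definition by operators is in the spirit of \cite{GKV}. In type $A$, pulling strings to produce cellular bases is the method of \cite{Web17,Bow,MT}, and ordering by a norm goes back to the theory of instability \cite{Kir}. Our filtration of $\bA$ is an affine cell chain in the sense of \cite{KX}; compare \cite{KLM}. Lemma~\ref{lem:modular} is a form of the categorified Serre relation of \cite{KL}. The form of the algorithm in Theorem~C comes from \cite{KN} and \cite[Section~6]{BDDMP}. The positivity behind it comes from the decomposition theorem, as in \cite{VV}.

\smallskip\noindent{\bf Scope. }
The $\ell$ additional components of our shapes are single rows, as for the generalised blob algebras of \cite{MW}. We do not obtain bases of the quotients of \cite{PW} themselves. We do not claim that the graded algebras of Theorem~B are blocks of the algebras of Theorem~A. Finally, the symplectic blob algebras are quotients of our algebras of large level, but their cell modules are not in general among ours, so Theorem~C is a different statement from the conjecture of \cite{BDDMP}.

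\smallskip\noindent{\bf Structure of the paper. }
Section~\ref{sec:2} introduces the algebra $\bA$. In Section~\ref{sec:3} we construct its calibrated modules at generic parameters and show that they control all characters. Section~\ref{sec:4} defines the quotients. In Section~\ref{sec:5} we construct their cellular bases and prove Theorems~A and~B. Section~\ref{sec:6} contains the proof of Theorem~C.

\section{Two-boundary algebras}\label{sec:2}

Fix $n\geq1$ and let $W$ be the group of signed permutations of $\{\pm1,\dots,\pm n\}$. We treat the Hecke and quiver Hecke algebras together. In each setting we have a base ring $R$ and a commutative group $\GG$, written multiplicatively, with points $\bq,\ba_1,\ba_2$. We also have a ring $P$ of functions of $n$ variable points $X_1,\dots,X_n$ of $\GG$, and an equation $\lb g$ for the identity of $\GG$.
\begin{enumerate}
\item[(H)] $R=\ZZ[q^{\pm1},q_0^{\pm1},q_n^{\pm1}]$ and $\GG=\GG_m$, with $\bq=q$, $\ba_1=q_0q_n$, $\ba_2=-q_0q_n^{-1}$. We take $P=R[X_1^{\pm1},\dots,X_n^{\pm1}]$ and $\lb g=1-g^{-1}$.
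\item[(Q)] $R=\Bbbk[\hbar,a_1,a_2]$ with $\operatorname{char}\Bbbk\neq2$, and $\GG=\Bbbk^\times\times\GG_a$. The first factor is discrete, and its coordinate is called the {\sf residue}. We take $\bq=(q,\hbar)$ and $\ba_k=(\alpha_k,a_k)$. For a $W$-orbit $\beta\subset(\Bbbk^\times)^n$ we put $P=\bigoplus_{\bi\in\beta}R[y_1,\dots,y_n]e_\bi$, with $X_s=(i_s,y_s)$ on the component $\bi$. We set $\lb{(i,y)}=y$ if $i=1$, and $\lb{(i,y)}=1$ otherwise. The variables $y_s,\hbar,a_k$ have degree $2$.
\end{enumerate}
We put $X_{-s}=X_s^{-1}$, let $W$ act by $w(X_s)=X_{w(s)}$, and write $Z=P^W$.

\subsection{Walls and their labels}
For $x\in\RR^n$ put $x_{-s}=-x_s$ and $(wx)_{w(s)}=x_s$. Fix real numbers $\rho_1,\rho_2>n$ such that $1,\rho_1,\rho_2$ are linearly independent over $\mathbb Q$. We consider the following affine functions on $\RR^n$, each with a {\sf label} in $P$. The indices $r,s$ may have either sign.
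\[
\begin{array}{lll}
\text{\sf roots:}&\zeta=x_s-x_r\quad(r\neq s),&\lb\zeta=\lb{X_s/X_r};\\[2pt]
\text{\sf bonds:}&\gamma=x_s-x_r-1\quad(r\neq\pm s),\qquad&\lb\gamma=\lb{\bq^{-2}X_s/X_r};\\[2pt]
&\gamma=x_s-\rho_k\quad(k=1,2),&\lb\gamma=\lb{X_s/\ba_k}.
\end{array}
\]
Labels of distinct bonds are coprime. The zero sets of roots and bonds are the {\sf walls}. A point on no wall is {\sf generic}, and a component of the set of generic points is a {\sf chamber}. A {\sf region} is a component of the complement of the bond walls alone, and we denote a region by any of its points. In (Q), a root or bond is {\sf active} at $\bi$ if its label is not $1$ there. In (H) all of them are active.

Let $w_\zeta$ be the reflection in $\zeta$. We let $\partial_\zeta$ be the operator $\lb\zeta^{-1}(1-w_\zeta)$ on the components where $\zeta$ is active, and the identity on the others. Let $\delta$ be the product of the labels of the roots which are negative on $0<x_1<\dots<x_n$.

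\begin{lem}\label{lem:frob}
Let $W'$ be the stabiliser of $x\in\RR^n$ and let $\delta_x=\delta/\prod_{\zeta(x)>0}\lb\zeta$. Then $P$ is free over $P^{W'}$, and $\tr_x(g)=\sum_{w\in W'}w(g/\delta_x)$ is a Frobenius form. In particular $\End_{P^{W'}}(P)=P\tr_xP$.
\end{lem}

\begin{proof}
This is classical. On each component the relevant group is a product of symmetric and hyperoctahedral groups. So $P$ is obtained from $P^{W'}$ by successively adjoining roots of monic polynomials, and $\delta_x$ generates the different.
\end{proof}

\subsection{The weighted algebra}
For a region $x$ put $\varphi_x=\prod_{\gamma(x)>0}\lb\gamma$, the product being over bonds.

\begin{defn}\label{def:A}
We let $\bA=\bigoplus_{x',x}\bA(x',x)$, summed over pairs of regions, where
\[
\bA(x',x)=\{D\in\End_Z(P)\mid D(\varphi_xP)\subseteq\varphi_{x'}P\}.
\]
The product is composition, and $1_x$ denotes the identity of $\bA(x,x)$.
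\end{defn}

Each $w\in W$ is an invertible element of $\bA(wx,x)$. A path between generic points is {\sf minimal} if it crosses the walls one at a time and crosses none twice. We attach an operator to it by composing the following: $\lb\gamma$ when a bond $\gamma$ becomes positive, $1$ when a bond becomes negative, and $\partial_\zeta$ when a root $\zeta$ becomes positive. We write $\psi(x',x)\in\bA(x',x)$ for the operator of a minimal path from $x$ to $x'$.

\begin{prop}\label{prop:basis}
Let $x,x'$ be generic. For any choice of minimal paths, the elements $w^{-1}\psi(wx',x)$, for $w\in W$, form a basis of $\bA(x',x)$ as a left or right $P$-module.
\end{prop}

\begin{proof}
By equivariance we may use the elements $\psi(x',wx)w$ instead. Let $l(x',x)$ be the number of root walls separating $x$ and $x'$. Expanding the product gives
\begin{equation}\label{eq:lead}
\psi(x',x)=\frac{\prod_{\gamma(x)<0<\gamma(x')}\lb\gamma}{\prod_{\zeta(x)<0<\zeta(x')}\lb\zeta}+\sum_{l(x',wx)<l(x',x)}g_w\,w
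\end{equation}
with rational functions $g_w$. This proves linear independence.

Let $D=\sum_wD_ww\in\bA(x',x)$. By Lemma~\ref{lem:frob}, $\End_Z(P)$ is spanned by the operators $\sum_wg\,w(h/\delta)\,w$ with $g,h\in P$. Hence the only poles of $D_w$ are simple poles along root labels, and $D_w+D_{w_\zeta w}$ has no pole along $\lb\zeta$.

Choose $w$ with $D_w\neq0$ and $l(x',wx)$ maximal. If $\zeta$ does not separate $wx$ from $x'$, then $l(x',w_\zeta wx)>l(x',wx)$, so $D_w$ has no pole along $\lb\zeta$. Thus $g=D_w\prod_{\zeta(wx)<0<\zeta(x')}\lb\zeta$ lies in $P$. The same argument for $\varphi_{x'}^{-1}D\varphi_x$ shows that $g\varphi_{wx}/\varphi_{x'}\in P$. By coprimality, $g$ is divisible by $\prod_{\gamma(wx)<0<\gamma(x')}\lb\gamma$. We may therefore cancel $D_w$ by a left or right multiple of $\psi(x',wx)w$, and continue by induction.
\end{proof}

By \eqref{eq:lead}, each $\bA(x',x)$ still acts faithfully on $P$ after we specialise $R$ to a field.

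The adjoint of $D=\sum D_ww$ for the form $\tr_0(gh)$ is $D^*=\delta(\sum w^{-1}D_w)\delta^{-1}$. For $D\in\bA(x',x)$ we put
\[
D^\star=\varphi_xD^*\varphi_{x'}^{-1}=(\varphi_{x'}^{-1}D\varphi_x)^*\in\bA(x,x').
\]
This is an anti-involution of $\bA$ which fixes every $P1_x$ pointwise.

In (Q), suppose that $D\in e_\bj\bA(x',x)e_\bi$ raises the degrees of polynomials by $d$. We give it degree $d+\frac12(\deg\varphi_xe_\bi-\deg\varphi_{x'}e_\bj)$. Then $\star$ preserves degrees and each $w\in W$ has degree $0$. Crossing an active bond wall has degree $1$, and crossing an active root wall has degree $-2$.

\subsection{The Hecke and quiver Hecke algebras}
Let $x_\infty=(M,2M,\dots,nM)$ with $M\gg0$, and write $1_\infty$ for its idempotent. Let $\zeta_0=2x_1$ and $\zeta_b=x_{b+1}-x_b$, with reflections $w_0,\dots,w_{n-1}$. The operators $\tau_b=\psi(x_\infty,w_bx_\infty)w_b$ are
\[
\tau_0=\lb{X_1/\ba_1}\lb{X_1/\ba_2}\,\partial_{\zeta_0}w_0,\qquad
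\tau_b=\lb{\bq^{-2}X_{b+1}/X_b}\,\partial_{\zeta_b}w_b\quad(0<b<n).
\]
On $Wx_\infty$ each bond has the sign of its linear part, which is a multiple of a root. So a product of the $\tau_b$ along a reduced word comes from a minimal path. By Proposition~\ref{prop:basis}, $1_\infty\bA1_\infty$ is generated by $P$ and the $\tau_b$.

The {\sf two-boundary Hecke algebra} $H_n$ has generators $T_0,\dots,T_n$, the braid relations of affine type $C_n$, and the relations $(T_b-q_b)(T_b+q_b^{-1})=0$, where $q_b=q$ for $0<b<n$. Its Jucys--Murphy elements are $X_1=T_1^{-1}\cdots T_{n-1}^{-1}T_n\cdots T_1T_0$ and $X_{b+1}=T_bX_bT_b$. It is generated by these, their inverses and $T_0,\dots,T_{n-1}$. In its faithful polynomial representation on $P$ (see \cite{Lus,DR}) the element $T_b$ acts as $q_b+q_b^{-1}\tau_b$, for $0\leq b<n$. Therefore
\[
1_\infty\bA1_\infty=H_n\quad\text{in (H).}
\]

In (Q), set $\bA_0=\bA/(\hbar,a_1,a_2)$. Up to non-zero scalars, the $\tau_be_\bi$ are then the operators of the faithful polynomial representation of the {\sf orientifold quiver Hecke algebra} \cite{VV,PW,PR}. Therefore
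\[
1_\infty\bA_01_\infty=\sH_\beta\quad\text{in (Q).}
\]
For parameters excluded by the standing assumptions of \cite{BDDMP}, we take this as the definition of $\sH_\beta$.

\subsection{Characters}
Suppose that $\gamma$ is a bond and $\zeta$ is a root, and that $\gamma'=w_\zeta\gamma$ equals $\gamma-\zeta$. Take a point on these three walls and no others. It is adjacent to four regions $x_{\pm\pm}$, indexed by the signs of $\gamma$ and $\gamma'$.

\begin{lem}\label{lem:modular}
We have $\bA1_{x_{+-}}\oplus\bA1_{x_{-+}}\cong\bA1_{x_{++}}\oplus\bA1_{x_{--}}$.
\end{lem}

\begin{proof}
Put $S=P^{w_\zeta}$, $g=\lb\gamma$ and $g'=\lb{\gamma'}$. We claim that $P$ has an $S$-basis $b_1,b_2$ such that $b_1,gg'b_2$ is a basis of $gP$.

Where $\zeta$ and $\gamma$ are both active, $g-g'$ is a unit multiple of $\lb\zeta$. So $\{1,g\}$ and $\{1,g'\}$ are bases, and we take $b_1=g$, $b_2=1$. Where $\zeta$ is active and $\gamma$ is not, $g=g'=1$. Where $\zeta$ is inactive, $\gamma$ is inactive on at least one of the two components exchanged by $w_\zeta$. We take $b_1$ to be the idempotent of that component and $b_2$ that of the other. This proves the claim.

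As pairs consisting of an $S$-module and a submodule, $(P,gP)$ and $(P,g'P)$ are therefore both isomorphic to $(S,S)\oplus(S,gg'S)$. Hence their sum is isomorphic to $(P,P)\oplus(P,gg'P)$. The common factor $\varphi_{x_{--}}$ lies in $S$, so this isomorphism and its inverse are matrices over $\bA$.
\end{proof}

A {\sf character} is a $W$-invariant function $f$ from regions to $\mathbb Q$ such that
\begin{equation}\label{eq:modular}
f(x_{+-})+f(x_{-+})=f(x_{++})+f(x_{--})
\end{equation}
in every situation as above. If $L$ is an $\bA$-module which is finite-dimensional over a field, then $x\mapsto\dim1_xL$ is a character. This applies to every simple module, because $\bA$ is a finite module over its central subring $Z$.

\section{Calibrated representations}\label{sec:3}

\subsection{Shapes and standard tableaux}
A {\sf shape} is a triple of partitions $\la=(\sigma^1,\sigma^2,\mu)$ of total size $n$. The boxes of $\sigma^1,\sigma^2$ are {\sf anchored} and those of $\mu$ are {\sf free}. We write $m$ for the number of rows of $\mu$. We number the boxes $1,\dots,n$, so that a point of $\RR^n$ is a filling of $\la$ by real numbers.

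Let $z_\la$ be the following filling. The box in row $a$ and column $b$ of $\sigma^k$ contains $\rho_k+b-a$. A free row of length $d$ contains $-\frac{d-1}2,-\frac{d-3}2,\dots,\frac{d-1}2$. The orbit $Wz_\la$ determines $\la$.

Let $\cC_\la$ be the set of points $z_\la+\xi$ such that $\xi$ increases strictly along all rows, and is positive and increases strictly down columns on the anchored boxes. This cone is cut out by its {\sf defining bonds}. There is one for each pair of adjacent boxes in a row, one for each pair of adjacent boxes in an anchored column, and the bond $x_s-\rho_k$ for the corner $s$ of each non-empty $\sigma^k$.

For such $\xi$ we have $(z_\la,\xi)\geq0$, by Chebyshev's inequality on each free row. Hence
\begin{equation}\label{eq:min}
z_\la\text{ is the unique point of least norm in }\overline{\cC}_\la.
\end{equation}

For a generic point $x$ we put
\[
\Std(\la,x)=Wx\cap\cC_\la,\qquad f_\la(x)=|\Std(\la,x)|.
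\]
After division by $M$, the elements of $\Std(\la)=\Std(\la,x_\infty)$ are the standard orientifold tableaux of the introduction.

Choose a generic $\xi$ as above whose entries on the $j$th free row lie in the interval $(j,j+1)$. We put $\stt_\la=z_\la+\epsilon\xi$ for small $\epsilon>0$, and write $1_\la$ for the idempotent of this point.

\begin{lem}\label{lem:facet}
Each defining bond of $\cC_\la$ supports a facet of the chamber of $\stt_\la$. The chamber across this facet has $z_\la$ in its closure, and $f_\la$ vanishes on it.
\end{lem}

\begin{proof}
Only the walls through $z_\la$ matter. Those which involve anchored boxes have constant sign on $\cC_\la$, and the defining bonds are the covering relations of the order on these boxes. While $\xi$ stays in the given intervals, the only walls it can meet on the free boxes are defining bonds. So we can cross any one defining bond, and no other wall, to reach a point $\stt'=z_\la+\epsilon\xi'$.

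Suppose that $w\stt'\in\cC_\la$. Then $wz_\la=z_\la$ by \eqref{eq:min}. Thus $w$ permutes the boxes within each anchored diagonal. Both $\stt'$ and $w\stt'$ increase down these diagonals, so $w$ fixes the anchored boxes. This is a contradiction if we crossed an anchored bond.

Otherwise, apply $w^{-1}$ to the free rows and their negatives. This divides the $2|\mu|$ free signed indices into chains. Along each chain $\xi'$ increases, and $z_\la$ runs from $-\frac{d-1}2$ to $\frac{d-1}2$ for a part $d$ of $\mu$. The last free row carries the largest values of $\xi'$, so it meets each chain in a final segment. A non-empty final segment ends with a value of $z_\la$ which is at least $\frac{\mu_m-1}2$. On the last row this value is the maximum, and it occurs once. So the last row is a whole chain, and $\xi'$ increases along it. Remove this row and its negative, and repeat. We find that $\xi'$ increases along every free row, which is again a contradiction.
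\end{proof}

\subsection{The calibrated modules}
Let $\hB_\la$ be the quotient of $P$ by the labels of the defining bonds of $\cC_\la$. In this ring $X_s=\ba_k\bq^{2(b-a)}$ for the box $s$ in row $a$ and column $b$ of $\sigma^k$. On the $j$th free row we have $X_s=c_j\bq^{2(z_\la)_s}$, where $c_j$ is a variable point of $\GG$.

In (H) we have $\hB_\la=R[c_1^{\pm1},\dots,c_m^{\pm1}]$. In (Q) we write $c_j=(\vartheta_j,t_j)$. Then $\hB_\la$ is a product of rings $R[t_1,\dots,t_m]$, one for each $\vartheta$ such that the resulting residue sequence lies in $\beta$. This product may be empty.

\begin{prop}\label{prop:calibrated}
Let $K$ be a field containing one of the factors of $\hB_\la$. There is an absolutely simple $K\otimes_R\bA$-module $M_\la$ with the following property. For each generic $x$, the space $1_xM_\la$ has a basis $\{\mathbf v_\stt\mid\stt\in\Std(\la,x)\}$, and if $\stt=wx$ then $g\in P$ acts on $\mathbf v_\stt$ by the image of $w(g)$ in $K$.
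\end{prop}

\begin{proof}
Let $p$ be the point of $\operatorname{Spec}(K\otimes_RP)$ given by $P\to K$. Its stabiliser $W_p$ is the product of the symmetric groups of the anchored diagonals, and the root labels vanishing at $p$ are those of $W_p$. The bond labels vanishing at $p$ are of three kinds: those joining adjacent diagonals of one $\sigma^k$, those joining adjacent boxes of a free row, and $\lb{X_s/\ba_k}$ for $s$ on the main diagonal of $\sigma^k$.

Let $\widehat Z$ be the completion of $K\otimes_RZ$ at the image of $p$. It is flat over $Z$. So $\widehat\bA=\widehat Z\otimes_Z\bA$ is given by Definition~\ref{def:A}, with $P$ replaced by the product of the completed local rings at the points of $Wp$. The idempotent $1_p$ of the factor at $p$ is full, since $W$ permutes the factors transitively. The algebra $1_p\widehat\bA1_p$ is given by Definition~\ref{def:A} for the ring $K[[Y_1,\dots,Y_n]]$, the group $W_p$ and the bonds just listed. Here $Y_s=X_s/X_s(p)-1$ in (H) and $Y_s=y_s-y_s(p)$ in (Q). The listed labels are unit multiples of elements $Y_r-Y_s$ or $Y_s$, and the other labels are units.

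The proof of Proposition~\ref{prop:basis} applies to this algebra. So it is generated by power series, $W_p$, divided differences and wall-crossings. These are the operators of the faithful polynomial representation of an ordinary quiver Hecke algebra \cite{KL}. The vertices of its graph are the anchored diagonals, the free boxes and two further vertices $\bullet_1,\bullet_2$. The edges come from the listed bonds. Each $\bullet_k$ occurs once, and its dot is set to zero. The point $z_\la+\xi$ corresponds to the word which lists the vertices of the boxes in increasing order of $\xi$, with the $\bullet_k$ placed at $0$. In this way $1_p\widehat\bA1_p$ is Morita equivalent to the completion of that quotient of the quiver Hecke algebra.

The words coming from $\cC_\la$ form one commutation class. In each of them, any two equal letters are separated by two neighbours of that letter. For such a class, \cite[Theorem~3.4]{KR} gives a simple module, over any field, which has one basis vector for each word in the class and on which the dots act as zero. Let $M_\la$ be the corresponding $\widehat\bA$-module. Then $1_p1_xM_\la$ has dimension $1$ if $W_px$ meets $\cC_\la$, and $0$ otherwise. No root wall of $W_p$ meets $\cC_\la$, so translating by $W$ gives the stated basis.
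\end{proof}

In particular, taking the setting (H), we see that $f_\la$ is a character.

\subsection{The lowest term of a character}

\begin{prop}\label{prop:char}
Let $f$ be a non-zero character, and let $z$ be a point of least norm in the closure of its support. Then $z\in Wz_\la$ for some shape $\la$. On the regions adjacent to $z_\la$, the function $f$ is a non-zero multiple of $f_\la$.
\end{prop}

\begin{proof}
Write a point near $z$ as $z+\epsilon\xi$. Then $f$ vanishes at this point if $(z,\xi)<0$. The walls through $z$, and the stabiliser of $z$, decompose as products over the pairs $\pm C$ of cosets $C\in\RR/\ZZ$. Choose one coset from each pair, including $\rho_1+\ZZ$ and $\rho_2+\ZZ$.

For each chosen $C$, list the signed indices $s$ with $z_s\in C$ in increasing order of $\xi_s$, and record the word in the letters $F_{z_s}$. If $\rho_k\in C$, insert a letter $\bullet$ at $\xi=0$. If $C=-C$, keep only the indices with $\xi_s>0$. These words determine the region up to the stabiliser of $z$. So near $z$ we may view $f$ as a multilinear function of the words. As a function of the word for $C$, it kills the following elements.
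\begin{enumerate}
\item[$(a)$] The two-sided ideal generated by $[F_t,F_{t'}]$ for $|t-t'|\neq1$, by $[F_t,[F_t,F_{t\pm1}]]$, by $[F_t,\bullet]$ for $t\neq\rho_k$, and by $[F_{\rho_k},[F_{\rho_k},\bullet]]$.
\item[$(b)$] If $C=-C$, the right ideal generated by the $F_t-F_{-t}$ and, when $C=\ZZ$, by $[F_0,F_1+F_{-1}]$.
\item[$(c)$] Every word with a final segment, not containing $\bullet$, whose subscripts have negative sum. If $C\neq-C$, also every word with an initial segment, not containing $\bullet$, whose subscripts have positive sum.
\end{enumerate}
The commutators in $(a)$ and the elements $F_t-F_{-t}$ compare points in the same region. The double commutators are instances of \eqref{eq:modular}. So is the last element of $(b)$: take $\gamma=x_r+x_s-1$ and $\zeta=2x_s$, where $z_r=1$ and $z_s=0$. For $(c)$, move the segment far enough outwards that $(z,\xi)<0$.

We now bound the quotient by these elements. The $F_t$, subject to $(a)$, generate the Lie algebra $\fn$ of strictly upper triangular matrices indexed by $C+\frac12$. Its roots are the intervals of $C$. Write $\fn=\fn_+\oplus\fn_0\oplus\fn_-$ according to the sign of the sum of an interval. We have $\fn_0=0$ unless $C=-C$.

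\smallskip\noindent{\bf Case 1: $C\neq-C$ and there is no $\bullet$.} We have $U(\fn)=U(\fn_+)U(\fn_-)$. So $(c)$ kills every non-empty word, and $z$ has no coordinates in $C$.

\smallskip\noindent{\bf Case 2: $\rho_k\in C$.} Adjoin $\bullet$ to the Lie algebra. By the PBW theorem, the words containing one $\bullet$ span $U(\fn_+)\,V\,U(\fn_-)$, where $V=\operatorname{ad}U(\fn)(\bullet)$. By $(c)$ only $V$ survives. By $(a)$, $V$ is a quotient of a fundamental representation of $\mathfrak{sl}_\infty$. The weight spaces of the latter are one-dimensional and indexed by partitions. So the quotient has dimension at most $1$. It is zero unless the coordinates of $z$ in $C$ are the contents of a partition, shifted by $\rho_k$.

\smallskip\noindent{\bf Case 3: $C=-C$.} Let $\mathfrak k\subset\fn$ be the fixed subalgebra of the involution $F_t\mapsto-F_{-t}$. It is the nilradical of a Borel subalgebra of an orthogonal Lie algebra, of type $D$ if $C=\ZZ$ and of type $B$ otherwise. Its simple root vectors are the elements in $(b)$, so they generate it. We have $\fn=\mathfrak k\oplus\fn_0\oplus\fn_-$. By $(b)$, $(c)$ and the PBW theorem, only $U(\fn_0)$ survives. The roots of $\fn_0$ are the nested intervals $[-t,t]$, so a monomial in them is determined by the multiset of absolute values of its letters. Again the quotient has dimension at most $1$. It is zero unless the coordinates of $z$ in $C$ are, up to sign, those of a union of free rows.

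\smallskip
Thus $z\in Wz_\la$ for some $\la$, and the possible restrictions of $f$ to the regions adjacent to $z_\la$ span a space of dimension at most $1$. By \eqref{eq:min}, the restriction of $f_\la$ is a non-zero element of this space.
\end{proof}

\section{The orientifold Ariki--Koike algebra}\label{sec:4}

\subsection{The definition}
Let $u$ be a variable. We write $[g]=1-gu$ in (H) and $[(i,y)]=1-yu$ in (Q). A {\sf self-dual polynomial of degree $2d$} has constant term $1$ and degree at most $2d$. In (H) we require its coefficients to satisfy $h_i=h_{2d-i}$, and in (Q) we require it to be even. Thus $\prod_{k=1}^d[c_k][c_k^{-1}]$ is self-dual. Its coefficients generate the symmetric polynomials in $\bar c_1,\dots,\bar c_d$, where $\bar c_k=c_k+c_k^{-1}$ in (H) and $\bar c_k=t_k^2$ in (Q).

We call $(-\frac12,\frac12)$ the {\sf window}. Let $x$ be a generic point with no coordinate equal to $\pm\frac12$, and let $j(x)$ be the number of $x_1,\dots,x_n$ in the window. We put
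\[
G_x(u)=\prod_{x_s>1/2}[\bq^{-1}X_s]\ \Big/\prod_{x_s>-1/2}[\bq X_s]\ \in\ 1+uP[[u]],
\]
where $s$ runs over signed indices.

Fix $\ell\geq0$. Put $N=\ell$ in (H) and $N=2\ell$ in (Q), and let $\chi(u)=1+\chi_1u+\dots+\chi_Nu^N$ have indeterminate coefficients. For $1\leq i\leq\ell$ we write $\kappa_i=\chi_i$ in (H) and $\kappa_i=\chi_{2i}$ in (Q). In (Q) we give $\chi_i$ degree $2i$.

\begin{defn}\label{def:AK}
Let $\bA^\ell$ be the quotient of $\bA[\chi_1,\dots,\chi_N]$ by the following relations, for all $x$ as above. If $j(x)>\ell$ then $1_x=0$. Otherwise put $d=\ell-j(x)$. Then $\chi(u)G_x(u)1_x$ is congruent modulo $u^{N+1}$ to a self-dual polynomial of degree $2d$. Explicitly, if $\chi G_x=\sum h_iu^i$, with $h_i=0$ for $i<0$, then
\begin{align*}
(h_{d+i}-h_{d-i})1_x&=0\quad\text{for }1\leq i\leq j(x)&&\text{in (H)},\\
h_i1_x&=0\quad\text{for }i\leq2\ell\text{ with $i$ odd or }i>2d&&\text{in (Q)}.
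\end{align*}
The {\sf orientifold Ariki--Koike algebra} of level $\ell$ is $H^\ell_n=1_\infty\bA^\ell1_\infty$, in the setting (H). Its graded version is $\sH^\ell_\beta=1_\infty\bA_0^\ell1_\infty$, where $\bA_0^\ell=\bA^\ell/(\hbar,a_1,a_2,\kappa_1,\dots,\kappa_\ell)$ in the setting (Q).
\end{defn}

In $\bA^\ell_0$ we have $G_x=\prod(1-y_s^2u^2)^{-1}$, the product being over the $s>0$ with $x_s$ in the window. The relations then force $\chi=1$. So $\bA_0^\ell$ is the quotient of $\bA_0$ by the relations
\begin{equation}\label{eq:gradedrel}
\mathrm h_k\big(y_s^2:\ s>0,\ |x_s|<\tfrac12\big)1_x=0\qquad\text{for }\ell-j(x)<k\leq\ell,
\end{equation}
where $\mathrm h_k$ is the complete symmetric polynomial. In particular $\sH^\ell_\beta$ is a graded quotient of $\sH_\beta$.

\begin{eg}
Move the first coordinate of $x_\infty$ into the window and back. This crosses only the two bonds $x_1-\rho_k$. So in $\sH_\beta^\ell$ we have $y_1^{2\ell+\Lambda(i_1)}e_\bi=0$, where $\Lambda(i)$ is the number of $k$ with $\alpha_k=i$. Thus $\sH^\ell_\beta$ is a quotient of one of the cyclotomic algebras of \cite{PW}.

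For $n=1$, the algebra $H_1^\ell$ is the quotient of $H_1[\kappa_1,\dots,\kappa_\ell]$ by $(T_0-q_0)F(X_1+X_1^{-1})$ for a polynomial $F$ of degree $\ell$. It has rank $4\ell+2$.
\end{eg}

\subsection{The relations on calibrated modules}
Let $W_\mu\subset W$ be the group generated by exchanging two free rows of equal length and by replacing a free row by its reversed negative. It preserves $z_\la$ and $\cC_\la$. It acts on $\hB_\la$ by permuting and inverting the $c_j$, and we put $B_\la=\hB_\la^{W_\mu}$. As in Lemma~\ref{lem:frob}, $\hB_\la$ is free over $B_\la$ of rank $|W_\mu|$. The ring $B_\la$ is a polynomial ring over $R$ in (H), and a product of such rings in (Q).

In (Q) the factors of $B_\la$ are indexed by the {\sf residue shapes} $\bla=(\la,\vartheta)$, with $\vartheta$ taken up to $W_\mu$. We fix a representative of each. We write $\bi_\bla\in\beta$ for its residue sequence and $W_\bla$ for its stabiliser in $W_\mu$. This is a reflection group, and we let $d_1,\dots,d_m$ be its degrees. Explicitly, $a$ rows of equal length with the same $\{\vartheta_j,\vartheta_j^{-1}\}$ contribute $1,2,\dots,a$ if $\vartheta_j\neq\pm1$, and $2,4,\dots,2a$ if $\vartheta_j=\pm1$. We put
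\begin{equation}\label{eq:b}
b^\ell_\bla(v)=\prod_{i=1}^m\frac{1-v^{4(\ell-m+i)}}{1-v^{2d_i}},
\end{equation}
which is zero if $m>\ell$.

Suppose that $m\leq\ell$. We add empty rows $\mu_{m+1}=\dots=\mu_\ell=0$, with new variables $c_{m+1},\dots,c_\ell$. In (Q) only their coordinates $t_k$ are used. We define
\begin{gather*}
B^\ell_\la=B_\la\otimes_RR[\bar c_{m+1},\dots,\bar c_\ell]^{\mathfrak S_{\ell-m}},\\
\chi_\la(u)=\prod_{s\text{ anchored}}\frac{[\bq X_s]}{[\bq^{-1}X_s]}\ \prod_{k=1}^\ell[\bq^{\mu_k}c_k][\bq^{\mu_k}c_k^{-1}]\ \in\ B^\ell_\la[[u]].
\end{gather*}
The first product has coefficients in $R$.

\begin{lem}\label{lem:telescope}
Let $x\in\cC_\la$. Each free row has at most one entry in the window, and no anchored entry lies there. If $m\leq\ell$ and we evaluate $G_x$ in $\hB_\la$, then
\[
\chi_\la(u)G_x(u)=\prod_k[g_k][g_k^{-1}]\qquad\text{with }g_k\in c_k\bq^\ZZ.
\]
The product is over the $\ell-j(x)$ rows, empty or not, with no entry in the window.
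\end{lem}

\begin{proof}
Consecutive entries of a row differ by more than $1$, and anchored entries exceed $1$ because $\rho_k>n$. This proves the first statement, and shows that the anchored factors of $\chi_\la$ and $G_x$ cancel.

On a free row of length $d$ the $X_s$ take the values $\bq^{1-d}c,\bq^{3-d}c,\dots,\bq^{d-1}c$, so the products in $G_x$ telescope. If the row has an entry in the window, it contributes $1/[\bq^dc]$, and its negative contributes $1/[\bq^dc^{-1}]$. If it has none, and exactly $a$ of its entries are negative, the two contributions are $[g]/[\bq^dc]$ and $[g^{-1}]/[\bq^dc^{-1}]$ with $g=\bq^{2a-d}c$.
\end{proof}

Every non-empty free row of $\stt_\la$ has an entry in the window, so $j(\stt_\la)=m$.

\begin{lem}\label{lem:Bl}
Suppose that $m\leq\ell$.
\begin{enumerate}
\item[$(i)$] The images in $\hB_\la[\chi]$ of the relations at $x=\stt_\la$ lie in $B_\la[\chi]$. The substitution $\chi\mapsto\chi_\la$ identifies the quotient of $B_\la[\chi]$ by these elements with $B_\la^\ell$.
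\item[$(ii)$] The ring $B_\la^\ell$ is finite and free over $R[\kappa]=R[\kappa_1,\dots,\kappa_\ell]$. In \emph{(H)} its rank is the number of distinct rearrangements of $(\mu_1,\dots,\mu_\ell)$. In \emph{(Q)} its factor $B_\bla^\ell$ has graded rank $b^\ell_\bla(v)$.
\end{enumerate}
\end{lem}

\begin{proof}
$(i)$ For $x=\stt_\la$, the proof of Lemma~\ref{lem:telescope} shows that $G_x$ has image in $B_\la[[u]]$, and that $\chi_\la G_x=\prod_{k>m}[c_k][c_k^{-1}]$. Passing from the $\chi_i$ to the $h_i$ is a unitriangular change of variables over $B_\la$. The relations leave $\ell-m$ of the $h_i$ free, and these are sent to polynomial generators of $B^\ell_\la$ over $B_\la$.

$(ii)$ Filter by degree in the $\bar c_k$ in (H), and in the $t_k$ in (Q). The leading term of the image of $\kappa_i$ is, up to sign, the $i$th elementary symmetric polynomial in $q^{\mu_1}\bar c_1,\dots,q^{\mu_\ell}\bar c_\ell$ in (H), and in $t_1^2,\dots,t_\ell^2$ in (Q). In (H), $B^\ell_\la$ is the ring of invariants of a Young subgroup of $\mathfrak S_\ell$. In (Q), $B_\bla^\ell$ is the ring of invariants of a reflection subgroup of the hyperoctahedral group of rank $\ell$. In both cases this ring is free over the leading terms, with the stated rank. A homogeneous basis over the leading terms is then a basis over $R[\kappa]$.
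\end{proof}

\subsection{Every module appears}

\begin{prop}\label{prop:cofinal}
Theorem~\emph{A}$(iv)$ holds. The kernel of $\sH_\beta\to\sH_\beta^\ell$ is concentrated in degrees greater than $4(\ell-n-n^2)$.
\end{prop}

\begin{proof}
Let $L$ be a finite-dimensional $H_n$-module over a field. Then $L'=\bA1_\infty\otimes_{H_n}L$ is finite-dimensional and $1_\infty L'=L$. Let $F(u)=\prod_s\det(1-qX_su\mid L')$, the product being over signed indices, and let $d$ be its degree. By Cramer's rule, each $F(u)G_x(u)$ acts on $L'$ as a polynomial of degree at most $d$. Take $\ell>d+2n$ and $\chi=F$. The relations involve only coefficients $h_i$ with $i\geq\ell-2n>d$, so they hold on $L'$.

By Proposition~\ref{prop:basis}, $\bA_0$ lives in degrees at least $-2n^2$. The relations \eqref{eq:gradedrel} have degree greater than $4(\ell-n)$. This gives the second statement.
\end{proof}

\section{Cellular basis of the orientifold Ariki--Koike algebra}\label{sec:5}

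\subsection{Idempotent ideals}
Fix a total order on shapes along which $|z_\la|$ weakly increases. Let $J_{\leq\la}$ and $J_{<\la}$ be the ideals of $\bA$ generated by the $1_\nu$ with $\nu\leq\la$ and $\nu<\la$ respectively. We fix $\la$ and write $\oA=\bA/J_{<\la}$, $\hB=\hB_\la$ and $B=B_\la$.

\begin{lem}\label{lem:ideals}
\begin{enumerate}
\item[$(i)$] The ideal $J_{<\la}$ kills $M_\la$.
\item[$(ii)$] Let $x$ be a region adjacent to $z_\la$. If $f_\la(x)=0$ then $1_x=0$ in $\oA$. Otherwise $1_x$ and $1_\la$ generate the same ideal of $\oA$.
\item[$(iii)$] The idempotents $1_\nu$, for all shapes $\nu$, generate $\bA$ as an ideal.
\end{enumerate}
\end{lem}

\begin{proof}
If $f_\la(\stt_\nu)\neq0$ then $Wz_\nu$ meets $\overline\cC_\la$. By \eqref{eq:min}, either $\nu=\la$ or $|z_\nu|>|z_\la|$. This proves $(i)$.

An idempotent lies in an ideal as soon as it kills every simple module which that ideal kills, because a Jacobson radical contains no non-zero idempotent. Let $L$ be a simple module, with character $f$. By Proposition~\ref{prop:char}, there is a point of least norm in the closure of its support of the form $z_\nu$, and $1_\nu L\neq0$. This proves $(iii)$.

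If $L$ is an $\oA$-module then $\nu\geq\la$, so $|z_\nu|\geq|z_\la|$. By Proposition~\ref{prop:char} again, $f$ is a multiple of $f_\la$, possibly zero, on the regions adjacent to $z_\la$. This proves $(ii)$.
\end{proof}

For $\stt=wx\in\Std(\la,x)$ we put $\psi_\stt=w^{-1}\psi(\stt,\stt_\la)$.

\begin{prop}\label{prop:tableaux}
The right action of $P$ on $1_x\oA1_\la$ factors through $\hB$. The elements $\psi_\stt$, for $\stt\in\Std(\la,x)$, form a basis over $\hB$.
\end{prop}

\begin{proof}
By Lemmas~\ref{lem:facet} and~\ref{lem:ideals}$(ii)$, the idempotent across each defining bond is zero in $\oA$. Crossing a bond and returning multiplies by its label, which gives the first statement.

If $wx\notin\cC_\la$, some defining bond separates $wx$ from $\stt_\la$. We choose a minimal path which crosses this bond first, and then $\psi(wx,\stt_\la)=0$ in $\oA$. By Proposition~\ref{prop:basis} the $\psi_\stt$ span.

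For each factor of $\hB$, the map $a\mapsto a\mathbf v_{\stt_\la}$ gives a surjection $\oA1_\la\otimes_{\hB}K\to M_\la$, because $M_\la$ is simple. Since $\dim1_xM_\la=f_\la(x)$, the $\psi_\stt$ are linearly independent.
\end{proof}

\subsection{The layers}
Let $W'$ be the stabiliser of $z_\la$ in the group of signed permutations of the free boxes. It contains $W_\mu$.

\begin{lem}\label{lem:image}
The image of $P^{W'}$ in $\hB$ is $B$.
\end{lem}

\begin{proof}
The image lies in $B$ because $W_\mu\subseteq W'$. For $t\in\frac12\ZZ_{\geq0}$, the group $W'$ permutes the free signed indices $s$ with $(z_\la)_s=t$. For these $s$, the points $\bq^{-2t}X_s$ map to the multiset of the $c_j^{\pm1}$ for which $\mu_j-2t$ is odd and positive. So the image contains all symmetric functions of this multiset.

In (H) it thus contains the coefficients of $\prod[c]$, taken over the multiset. In (Q) it contains the idempotents which record the residues in these multisets, and these separate the factors of $B$. It also contains, for each residue, the coefficients of $\prod[c]$ taken over the members with that residue. Dividing the polynomials for $t$ by those for $t+1$ isolates the rows of length $2t+1$. The coefficients of these quotients generate $B$.
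\end{proof}

Let $z'$ agree with $z_\la$ on the free boxes and be zero on the others. Put $\stu=\stt_\la+\epsilon'z'$ with $\epsilon\ll\epsilon'\ll1$. Then $\stu\in\cC_\la$, and every bond through $z_\la$ on the free boxes is positive at $\stu$. So the region of $\stu$ is stable under $W'$, and
\[
\mathcal N=\End_{P^{W'}}(P)\subseteq\bA(\stu,\stu).
\]
As in the proof of Lemma~\ref{lem:facet}, we have $\Std(\la,\stu)=W'\stu$.

The segment from $\stt_\la$ to $\stu$ crosses no root wall, so its operator is a product $\eta$ of bond labels. For $w\in W'$, the segment from $\stu$ to $w\stu$ crosses only root walls of $W'$. After a small perturbation the two segments form a minimal path. Hence we may take
\begin{equation}\label{eq:eta}
\psi_{w\stu}\in\mathcal N\eta\qquad\text{for all }w\in W'.
\end{equation}

The region of $\stu$ contains a point with stabiliser $W'$. Let $\tr_\la\in\mathcal N$ be the form attached to this point by Lemma~\ref{lem:frob}. The factor removed from $\delta$ in that lemma is $W'$-invariant, and so is $\varphi_\stu$. Therefore $\tr_\la^\star=\tr_\la$. We define
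\[
\Delta_\la=\oA\tr_\la,\qquad\Delta_\la^\star=\tr_\la\oA .
\]

\begin{prop}\label{prop:layer}
\begin{enumerate}
\item[$(i)$] The right action of $P^{W'}$ on $\Delta_\la$ factors through $B$, and $\tr_\la\oA\tr_\la=B\tr_\la$ is free of rank one.
\item[$(ii)$] The map $a\otimes b\mapsto a\eta b$ is an isomorphism $\Delta_\la\otimes_B\hB\to\oA1_\la$. Each $1_x\Delta_\la$ is free over $B$ of rank $f_\la(x)$.
\item[$(iii)$] The map $a\tr_\la\otimes\tr_\la a'\mapsto a\tr_\la a'$ is an isomorphism $\Delta_\la\otimes_B\Delta_\la^\star\to J_{\leq\la}/J_{<\la}$. For each factor of $\hB$, it induces an isomorphism $(\Delta_\la\otimes_B\Delta_\la^\star)\otimes_BK\to\End_K(M_\la)$.
\end{enumerate}
\end{prop}

\begin{proof}
Choose $g\in P$ with $\tr_\la(g)=1$, and put $e=g\tr_\la$. This is an idempotent, and it generates $\mathcal N$ as an ideal. We have $\Delta_\la=\oA e$, and left multiplication by $g$ identifies $\Delta_\la^\star$ with $e\oA$. By Lemma~\ref{lem:ideals}$(ii)$, $e$ and $1_\la$ generate the same ideal of $\oA$. So $Q=e\oA1_\la$ is a Morita equivalence between $E=e\oA e$ and $E'=1_\la\oA1_\la$.

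By Lemma~\ref{lem:frob} we have $e\mathcal N=eP$. Proposition~\ref{prop:tableaux} and \eqref{eq:eta} then give $Q=e\eta\hB$. Moreover $Q$ is faithful over $E'$, which contains $\hB$. So $Q$ is a free right $\hB$-module of rank one, and
\[
E=\End_{E'}(Q)\subseteq\End_{\hB}(Q)=\hB.
\]
An element $b\in P^{W'}$ commutes with $e\eta$. Hence $E$ contains $B$, by Lemma~\ref{lem:image}.

We now compare ranks in $E'=\End_E(Q)\subseteq\End_B(\hB)$. The right-hand side has rank $|W_\mu|^2$ over $B$. The left-hand side has rank $f_\la(\stt_\la)|W_\mu|$, and $\Std(\la,\stt_\la)$ contains $W_\mu\stt_\la$. So the ranks are equal, and
\begin{equation}\label{eq:diag}
\Std(\la,\stt_\la)=W_\mu\stt_\la.
\end{equation}
It follows that $E$ commutes with all of $\End_B(\hB)$. Hence $E=B$, which proves $(i)$.

Morita theory gives $\oA1_\la\cong\oA e\otimes_EQ$, which is the isomorphism in $(ii)$. As $\hB$ is free over $B$, Proposition~\ref{prop:tableaux} shows that $1_x\Delta_\la$ is projective of rank $f_\la(x)$. In (Q) it is graded, and so it is free. In (H) it is free by Swan's theorem that finitely generated projective modules over $\ZZ[x_1^{\pm1},\dots,x_r^{\pm1},y_1,\dots,y_s]$ are free \cite{Swa}.

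The map in $(iii)$ is the multiplication $\oA e\otimes_Ee\oA\to\oA e\oA$, so it is onto. By $(ii)$ and the proof of Proposition~\ref{prop:tableaux} we have $M_\la\cong\Delta_\la\otimes_BK$. So $B$ acts on $eM_\la$ by scalars, and we obtain a $K$-linear map $(\Delta_\la\otimes_B\Delta_\la^\star)\otimes_BK\to\End_K(M_\la)$. Its image is a non-zero ideal, because $M_\la$ is absolutely simple. The dimensions agree, so it is bijective. Since $\Delta_\la\otimes_B\Delta_\la^\star$ is free over $B$, the multiplication map is injective.
\end{proof}

\subsection{Degrees of tableaux}
In this subsection we work in (Q). Let $\bla=(\la,\vartheta)$ be a residue shape, and let $d_\bla$ be the number of reflections in $W_\bla$. For $\stt=wx\in\Std(\la,x)$ we put $\res(\stt)=w^{-1}\bi_\bla$ and
\begin{equation}\label{eq:deg}
\deg\stt=d_\bla+\#\{\text{bond walls}\}-2\,\#\{\text{root walls}\}.
\end{equation}
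Here we count the walls which are active at $\bi_\bla$ and separate $\stt$ from $\stt_\la$.

Let $\Delta_\bla$ be the summand of $\Delta_\la$ over the factor $B_\bla$ of $B$. On this factor $\tr_\la$ has degree $-2N'$, where $N'$ is the number of root walls of $W'$ which are active at $\bi_\bla$. We grade $\Delta_\bla$ so that its generator $\tr_\la$ has degree $-N'$. The isomorphism of Proposition~\ref{prop:layer}$(iii)$ then preserves degrees.

\begin{lem}\label{lem:deg}
The $B_\bla$-module $e_\bj1_x\Delta_\bla$ has a homogeneous basis indexed by the $\stt\in\Std(\la,x)$ of residue $\bj$, with degrees $\deg\stt$.
\end{lem}

\begin{proof}
The element $\psi_\stt e_{\bi_\bla}$ has degree $\deg\stt-d_\bla$. The isomorphism of Proposition~\ref{prop:layer}$(ii)$ lowers degrees by $N'-\deg(\eta e_{\bi_\bla})$. So it suffices to show that this number is $d_\bla$.

Consider two different free rows of lengths $d\geq d'$ with the same parity. If their residues $\vartheta_j$ are equal, they contribute $d'$ to $N'$, and they contribute $d'-\delta_{d,d'}$ active factors to $\eta$. If their residues are mutually inverse, the same counts arise between one row and the negative of the other. Finally, a row of length $d$ with $\vartheta_j=\pm1$, taken with its own negative, contributes $\lceil d/2\rceil$ and $\lceil d/2\rceil-1$ respectively. There are no other contributions, and the differences count the reflections in $W_\bla$.
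\end{proof}

\subsection{The cellular basis}

\begin{thm}\label{thm:main}
In both settings, the images of the ideals $J_{\leq\la}$ generate an exhaustive $\star$-stable filtration of $\bA^\ell$. The layer for $\la$ is
\[
\Delta_\la\otimes_{B_\la}B^\ell_\la\otimes_{B_\la}\Delta_\la^\star
\]
if $m\leq\ell$, and it is zero if $m>\ell$.
\end{thm}

\begin{proof}
The relations are fixed by $\star$, and the filtration is exhaustive by Lemma~\ref{lem:ideals}$(iii)$. If $m>\ell$ then $1_\la=0$ in $\bA^\ell$, because $j(\stt_\la)=m$.

Suppose that $m\leq\ell$. By Proposition~\ref{prop:layer}, the layer is a quotient of $\Delta_\la\otimes_BB[\chi]\otimes_B\Delta_\la^\star$. Let $r1_\la$ be one of the relations at $\stt_\la$. By Lemma~\ref{lem:Bl}$(i)$, $r$ has image $\bar r\in B[\chi]$. In the notation of the proof of Proposition~\ref{prop:layer} we have $\bar rQ=Qr$ and $e\in Q\,\oA e$. So $\bar re$ lies in the ideal generated by $r1_\la$. By Lemma~\ref{lem:Bl}$(i)$, the layer is a quotient of $\Delta_\la\otimes_BB^\ell_\la\otimes_B\Delta_\la^\star$.

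To see that there are no further relations, take a factor of $\hB[\bar c_{m+1},\dots,\bar c_\ell]$ and a field $K$ containing it. Let $\chi$ act on $M_\la$ by the truncation of $\chi_\la$. The series $G_x$ acts on $\mathbf v_\stt$ by the image of $G_\stt$. By Lemma~\ref{lem:telescope}, all the relations of $\bA^\ell$ hold on $M_\la$. The ideal $J_{<\la}$ kills $M_\la$, so the layer maps to $\End_K(M_\la)$. By Proposition~\ref{prop:layer}$(iii)$, the corresponding summand of the free $B_\la^\ell$-module $\Delta_\la\otimes_BB^\ell_\la\otimes_B\Delta_\la^\star$ maps injectively.
\end{proof}

Choose elements $a_\stt\in\bA$, for $\stt\in\Std(\la)$, such that the $a_\stt\tr_\la$ form a $B_\la$-basis of $1_\infty\Delta_\la$. Let $b$ run over lifts to $P^{W'}[\chi]$ of an $R[\kappa]$-basis of $B^\ell_\la$. In (Q) we do this factor by factor, with homogeneous elements. By Theorem~\ref{thm:main}, the elements
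\begin{equation}\label{eq:cell}
c^{\,b}_{\sts\stt}=a_\sts\,b\,\tr_\la\,a_\stt^\star
\end{equation}
form an $R[\kappa]$-basis of $1_\infty\bA^\ell1_\infty$, and $(c^{\,b}_{\sts\stt})^\star=c^{\,b}_{\stt\sts}$. The same construction applies to $\bA^\ell$ itself. Since the layers are free, the filtration is preserved by every specialisation of $R[\kappa]$.

\begin{proof}[Proof of Theorem~A]
By Lemma~\ref{lem:Bl}$(ii)$, the rank of $H_n^\ell$ is the sum of $|\Std(\la)|^2$ over all $\ell$-shapes. Suppose that the bipartition has size $n_0$ and the rows have lengths $n_1,\dots,n_\ell$. Then $|\Std(\la)|$ is $2^{n-n_0}\binom{n}{n_0,\dots,n_\ell}$ times the number of standard bitableaux. The squares of the latter numbers sum to $2^{n_0}n_0!$. This proves $(i)$.

Let $K$ be the algebraic closure of the field of fractions of $R[\kappa]$. The domain $B^\ell_\la$ has characteristic zero, so $B^\ell_\la\otimes_{R[\kappa]} K$ is a product of copies of $K$, as many as there are rearrangements of $(\mu_1,\dots,\mu_\ell)$. Each embedding $B^\ell_\la\to K$ extends to $\hB_\la[\bar c_{m+1},\dots,\bar c_\ell]$, and so gives a module $M_\la$. By Proposition~\ref{prop:layer}$(iii)$, the layer becomes the product of the corresponding matrix algebras $\End_K(1_\infty M_\la)$. This proves $(ii)$.

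Over an algebraically closed field, the specialisation of $B_\la^\ell$ has a chain of ideals with one-dimensional quotients. Choose the elements $b$ compatibly with this chain, and order the pairs $(\la,b)$ first by $\la$ and then by the chain. Modulo lower terms, left multiplication changes only the index $\sts$ in \eqref{eq:cell}, with coefficients independent of $\stt$. So \eqref{eq:cell} is a cellular basis, which proves $(iii)$. Part $(iv)$ is Proposition~\ref{prop:cofinal}.
\end{proof}

\begin{proof}[Proof of Theorem~B]
The specialisation of $B^\ell_\bla$ is a positively graded algebra with $\Bbbk$ in degree zero, and its graded dimension is $b^\ell_\bla(v)$. Order a homogeneous basis by decreasing degree. As above, \eqref{eq:cell} is then a cellular basis of $\sH_\beta^\ell$. By Lemma~\ref{lem:deg} we have $\deg c^{\,b}_{\sts\stt}=\deg\sts+\deg\stt+\deg b$. Since $\deg b$ is even, we may give $\sts$ the degree $\deg\sts+\frac12\deg b$ in the cell $(\bla,b)$, and the basis is graded cellular. The dimension formula follows. The last statement follows from Proposition~\ref{prop:cofinal}.
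\end{proof}

\begin{rmk}
The algebra $\sH^\ell_\beta$ is non-zero exactly when $\beta$ has a residue shape with at most $\ell$ free rows. In level zero we have $T_0=q_0$, because the path defining $\tau_0$ passes through the window. Comparing ranks shows that $H_n^0$ is the finite Hecke algebra of type $B_n$ generated by $T_1,\dots,T_n$.
\end{rmk}

\section{An LLT-style algorithm for graded decomposition matrices}\label{sec:6}

\subsection{The algorithm}
We work in (Q), and refine the order on shapes to a total order on residue shapes. Put $\Delta(\bla)=\Delta_\bla\otimes_{B_\bla}\Bbbk$. By Proposition~\ref{prop:layer},
\begin{equation}\label{eq:cellmod}
\Delta(\bla)\cong(\bA/J_{<\la})1_\la\otimes_P\Bbbk
\end{equation}
up to a shift, where $P$ acts on $\Bbbk$ at the origin of the component $\bi_\bla$. Up to shifts, these are the cell modules of $\bA_0^\ell$, for any $\ell\geq m$.

The cell form on $\Delta(\bla)$ is non-zero because $\tr_\la g\tr_\la=\tr_\la$. By the theory of graded cellular algebras \cite{GL,HM}, the module $\Delta(\bla)$ has a simple head $L(\bla)$, whose weight spaces have graded dimensions invariant under $v\mapsto v^{-1}$. The other composition factors are shifts of modules $L(\bnu)$ with $\bnu>\bla$. The $L(\bla)$ are all the graded simple $\bA_0$-modules, up to shift. We write $d_{\bla\bnu}(v)$ for the graded multiplicity of $L(\bnu)$ in $\Delta(\bla)$.

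The cell modules of $\sH^\ell_\beta$ are shifts of the $1_\infty\Delta(\bla)$ with $m\leq\ell$, and its simple modules are the non-zero $1_\infty L(\bla)$ among these. So its graded decomposition numbers are among the $d_{\bla\bnu}(v)$.

We now define the tableau-counting polynomials
\[
\Delta_{\bla\bnu}=\sum_{\stt\in\Std(\la,\stt_\nu),\ \res(\stt)=\bi_\bnu}v^{\deg\stt}.
\]
By Lemma~\ref{lem:deg}, this is the graded dimension of $e_{\bi_\bnu}1_\nu\Delta(\bla)$. By Lemma~\ref{lem:ideals}$(i)$ and \eqref{eq:diag}, it is zero for $\bnu<\bla$, and $\Delta_{\bnu\bnu}\neq0$. For $\bla<\bnu$ consider the recursion
\begin{equation}\label{eq:LLT}
a_{\bla\bnu}+n_{\bla\bnu}\,\Delta_{\bnu\bnu}=\Delta_{\bla\bnu}-\sum_{\bla<\bpi<\bnu}n_{\bla\bpi}\,a_{\bpi\bnu},
\end{equation}
where we require that $n_{\bla\bnu}\in v\ZZ[v]$ and that $a_{\bla\bnu}$ be invariant under $v\mapsto v^{-1}$. We set $n_{\bla\bla}=1$, and $n_{\bla\bnu}=0$ for $\bnu<\bla$.

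The polynomial $\Delta_{\bnu\bnu}$ is the graded dimension of $e_{\bi_\bnu}1_\nu L(\bnu)$, so it is invariant under $v\mapsto v^{-1}$. Hence the right-hand side of \eqref{eq:LLT} determines $n_{\bla\bnu}(v)-n_{\bla\bnu}(v^{-1})$. The recursion therefore has at most one solution, and it can be computed step by step.

\subsection{The proof of Theorem C}
Let $\Bbbk=\CC$ and fix $\bi\in\beta$. Let $V=\CC^{2n}$ be the symplectic space with basis indexed by $\pm1,\dots,\pm n$, and let $t=\operatorname{diag}(i_s)\in\mathrm{Sp}(V)$. Let $G$ be the centraliser of $t$, which is connected and reductive. Let $U$ be the direct sum of the $q^2$-eigenspace of $t$ on $\bigwedge^2V$ and its $\alpha_1$- and $\alpha_2$-eigenspaces on $V$.

The roots of $G$ are the roots active at $\bi$. The non-zero weights of $U$ are the linear parts of the bonds active at $\bi$. A generic point $x$ determines the Borel subgroup $G_x$ whose roots are positive at $x$. It also determines the $G_x$-stable subspace $U_x$ spanned by the weight vectors whose bonds are positive at $x$.

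Let $\mathcal L_x$ be the direct image of the constant perverse sheaf under the projective map $G\times_{G_x}U_x\to U$. Let $\mathcal L=\bigoplus\mathcal L_x$, with one generic point $x$ taken from each region. We use the following description of generalised quiver Hecke algebras; see \cite{Sau} and \cite[Section~2]{Web16}, and compare \cite{VV}.

\begin{thm}\label{thm:geom}
The algebra $\Ext_G^\bullet(\mathcal L,\mathcal L)$ acts faithfully on $\bigoplus_x\CC[y_1,\dots,y_n]$. Its image is generated by the polynomials, the Weyl group of $G$, and the following operators: push-forward and pull-back along a codimension one inclusion $U_x\subset U_{x'}$, which have degree $1$ and act by the weight of $U_{x'}/U_x$ and by $1$; and divided differences across root walls, which have degree $-2$.
\end{thm}

By Proposition~\ref{prop:basis}, these are the generators of $e_\bi\bA_0e_\bi$. So the two graded algebras are isomorphic.

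\begin{proof}[Proof of Theorem~C]
The idempotent $e_\bi$ is full in $\bA_0$, since $W$ is transitive on $\beta$. By the decomposition theorem and the relative hard Lefschetz theorem, $\mathcal L=\bigoplus_bV_b\otimes\mathrm{IC}_b$. Here the $\mathrm{IC}_b$ are distinct simple equivariant perverse sheaves, and the $V_b$ are graded vector spaces whose graded dimensions are invariant under $v\mapsto v^{-1}$.

The $V_b$ are the graded simple modules of the Ext algebra. By this invariance they are the $e_\bi L(\bnu)$, with no shift. The multiplicity of $V_{b'}$ in the projective cover of $V_b$ is $\dim_v\Ext_G^\bullet(\mathrm{IC}_b,\mathrm{IC}_{b'})$, which lies in $\delta_{b,b'}+v\ZZ_{\geq0}[[v]]$. The module $\Delta(\bla)$ is a quotient of the projective cover of $L(\bla)$. Hence $d_{\bla\bnu}\in v\ZZ[v]$ for $\bla\neq\bnu$.

Put $a_{\bpi\bnu}=\dim_ve_{\bi_\bnu}1_\nu L(\bpi)$. Taking weight spaces in a composition series gives $\Delta_{\bla\bnu}=\sum_\bpi d_{\bla\bpi}a_{\bpi\bnu}$. So the $d_{\bla\bnu}$ and $a_{\bla\bnu}$ solve \eqref{eq:LLT}, and uniqueness gives $d_{\bla\bnu}=n_{\bla\bnu}$.

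Now specialise the setting (H) to $\CC$, and put $\alpha_1=q_0q_n$ and $\alpha_2=-q_0q_n^{-1}$. A cell module of $H_n^\ell$ is $1_\infty\Delta_\la\otimes_{B_\la}\CC$ for a complex point of $B_\la$. Such a point is a residue shape $\bla$, for some orbit $\beta$. The substitution $X_s=i_s\exp(y_s)$ identifies the completions of $P$ along $\beta$ in the two settings, where in (Q) we have set $\hbar=a_1=a_2=0$. It is $W$-equivariant, and it matches the labels up to units.

The two completed weighted algebras act faithfully, and they are generated by $P$, $W$ and the wall-crossing operators. So they are isomorphic, compatibly with $P$ and with the idempotents $1_x$. Formula \eqref{eq:cellmod} holds in both settings, so the isomorphism matches the cell modules. Their composition multiplicities are therefore the numbers $n_{\bla\bnu}(1)$.
\end{proof}

Inverting the matrix $(n_{\bla\bnu})$ expresses the graded character of each $1_\infty L(\bla)$ in terms of standard orientifold tableaux. In particular, it decides which of these modules are non-zero.

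\begin{eg}
Let $n=2$ and let $\beta$ be the orbit of $(q,q)$, with $q,\alpha_1,\alpha_2$ generic. There are two residue shapes $\bla<\bnu$, neither with anchored boxes. The first has $\mu=(1,1)$ and $\vartheta=(q,q)$. The second has $\mu=(2)$ and $\vartheta=1$. We have $d_\bla=d_\bnu=1$, and \eqref{eq:deg} gives
\[
\Delta_{\bnu\bnu}=v+v^{-1},\qquad\Delta_{\bla\bnu}=1+v^2.
\]
So $n_{\bla\bnu}=v$. In level one only $\bnu$ survives, and $\sH^1_\beta$ is a $4\times4$ matrix algebra. In level two we have $b^2_\bnu=1+v^4$ and $b^2_\bla=1+v^2+v^4+v^6$. So $\sH^2_\beta$ has dimension $2\cdot4^2+4\cdot8^2=288$.
\end{eg}

\end{document}
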